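\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincoro}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{conjecture*}{Conjecture}

\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\e{\varepsilon}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\s{\sigma}
\def\cM{{\mathcal M}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\newcommand{\Tc}{T_{\textsc{cov}}}
\newcommand{\Th}{T_{\textsc{hit}}}
\newcommand{\fl}[1]{\left\lfloor #1\right\rfloor}

\begin{document}
\title{Cover time of a finite Markov chain:\\ the leading constant without reversibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the asymptotic cover time of an arbitrary irreducible Markov chain on $n$ states, provided that the cover time exceeds the maximal hitting time by a fixed power of $\ln\ln n$. The answer is an explicit multi-scale form of Matthews' lower bound, and it can be evaluated to within a factor $1+o(1)$ in deterministic polynomial time. Earlier general results of this precision go through the Gaussian free field and need reversibility. The proof rests on a structure theorem: the states of any chain can be split into $n^{o(1)}$ classes, on each of which the hitting times are comparable to those of a tree of directed cycles.
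\end{abstract}

\section{Introduction}
Let $(X_t)$ be an irreducible Markov chain on a set $V$ of $n$ states, for example the simple random walk on a connected graph or on a strongly connected digraph. Let $T_y=\min\{t\geq0:X_t=y\}$ and $H(x,y)=\E_xT_y$. The \emph{maximal hitting time} and the \emph{cover time} are
\[
\Th=\max_{x,y}H(x,y)\qquad\text{and}\qquad \Tc=\max_x\E_x\max_yT_y .
\]
Hitting times solve a linear system, whereas computing $\Tc$ exactly is \#P-hard~\cite{Agh1}. The two are linked by the bounds of Matthews~\cite{Mat}: for every $A\subseteq V$ with $|A|\geq2$,
\begin{equation}\label{matthews}
\min_{x\neq y\in A}H(x,y)\cdot\ln|A|\ \leq\ \Tc\ \leq\ (1+\ln n)\Th .
\end{equation}

The leading constant of $\Tc$ has mostly been found one model at a time. Dembo, Peres, Rosen and Zeitouni~\cite{DPRZ} found it for the two-dimensional torus. Cooper and Frieze found it for random regular graphs~\cite{CFreg}, the giant component~\cite{CFgiant} and random digraphs~\cite{CFdi}, using an estimate of first visit probabilities that requires rapid mixing. Cooper, Frieze and Lubetzky~\cite{CFL} treated random graphs with many vertices of degree two, where mixing is slow. Their conjecture on the emerging giant component was proved by Frieze, Pegden and Tkocz~\cite{FPT}. In the hardest case of~\cite{CFL} the upper bound takes up most of the paper, and it ends by matching a short application of~\eqref{matthews}. This suggests asking whether some form of Matthews' lower bound is sharp in general.

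For reversible chains there is a general theory. Kahn, Kim, Lov\'asz and Vu~\cite{KKLV} showed that a version of Matthews' bound is correct up to a factor $O((\ln\ln n)^2)$. Ding, Lee and Peres~\cite{DLP} determined $\Tc$ up to a constant factor, in terms of the expected maximum of the Gaussian free field. Following work of Ding~\cite{Ding}, Zhai~\cite{Zhai} proved that this relation is asymptotically exact when $\Th=o(\Tc)$. The expected maximum can in turn be approximated by an algorithm of Meka~\cite{Meka}.

These results describe the cover time through the commute times, and no such description can hold without reversibility. On a directed cycle all commute times equal $n$ and $\Tc=n-1$. On the complete graph they all equal $2(n-1)$ and $\Tc\sim n\ln n$. General bounds for non-reversible chains are given by Lehec~\cite{Lehec} and by Ding and Anantharam~\cite{DA}, but we know of no formula in the literature for the leading constant.

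We give such a formula here. It replaces the set $A$ in~\eqref{matthews} by an ordered hierarchy of sets. Let $H^*$ denote mean hitting times for the time reversal of the chain, and put
\[
D(x,y)=\tfrac12\big(H(x,y)+H^*(y,x)\big).
\]
For a graph with $m$ edges, $D$ is $m$ times the effective resistance. In general $D$ is not symmetric.

\begin{definition}\label{deftree}
A \emph{tree} of depth $L\geq0$ is a set of states, called \emph{leaves}, indexed bijectively by $[k_1]\times\cdots\times[k_L]$ and ordered lexicographically. Two leaves \emph{split at level $i$} if their indices first differ in coordinate $i$. We write $S_i=\ln(k_1\cdots k_i)$.

\emph{Weights} for the tree are two non-increasing sequences $(\a_i)_{i\leq L}$ and $(\b_i)_{i\leq L}$ with $0<\a_i\leq\b_i$. For leaves $x<y$ that split at level $i$, put $\rho(x,y)=\a_i$ and $\rho(y,x)=\b_i$. A weighted tree is \emph{separated} if every $k_i\geq2$ and $D(x,y)\geq\rho(x,y)$ for all distinct leaves $x,y$.
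\end{definition}

Given a weighted tree $\cT$, set $\a_{L+1}=\b_{L+1}=0$ and
\[
\psi_i(s)=\int_0^1\frac{du}{s+\a_i+u(\b_i-\a_i)},\qquad
I_i(t,t')=\sup_{s>-\a_{i+1}}\big\{t\,\psi_i(s)-t'\,\psi_{i+1}(s)\big\}.
\]
A sequence $t_1,\ldots,t_{L+1}\geq0$ with $t_{L+1}=0$ is \emph{admissible} if
\begin{equation}\label{adm}
\sum_{j\leq i}I_j(t_j,t_{j+1})\leq S_i\qquad\text{for all }i\leq L.
\end{equation}
The \emph{value} $\Lambda(\cT)$ is the supremum of $t_1$ over admissible sequences. Finally, let
\[
\cM=\sup\{\Lambda(\cT):\cT\text{ is a separated tree}\}.
\]
Our main theorem says that $\cM$ is the cover time.

\begin{maintheorem}\label{main}
There is an absolute constant $C$ such that the following hold, uniformly over all irreducible Markov chains on $n\geq16$ states.
\begin{enumerate}[(a)]
\item We have
\begin{equation}\label{mainformula}
\Tc=\Big(1+O\Big(\frac1{\ln\ln n}\Big)\Big)\cM+O\big((\ln\ln n)^C\,\Th\big).
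\end{equation}
\item Given a rational transition matrix, a deterministic polynomial-time algorithm computes a number that can replace $\cM$ in~\eqref{mainformula}.
\end{enumerate}
\end{maintheorem}

\begin{maincoro}\label{cor}
For any sequence of irreducible chains with $n\to\infty$ and $(\ln\ln n)^C\,\Th=o(\Tc)$, we have $\Tc\sim\cM$. Moreover, from any starting states, $\max_yT_y/\cM\to1$ in probability.
\end{maincoro}

Nothing is assumed about mixing, degrees or the stationary distribution. The ratio $\Tc/\Th$ always lies between $1$ and $1+\ln n$. By a theorem of Aldous~\cite{Ald}, concentration from all starting states as in Corollary~\ref{cor} requires this ratio to diverge.

A tree of depth one with $k$ leaves has value
\[
\frac{\b-\a}{\ln\b-\ln\a}\,\ln k ,
\]
to be read as $\a\ln k$ if $\a=\b$. So the minimum in~\eqref{matthews} is replaced by the \emph{logarithmic mean} of the forward and backward distances. The lower bound of~\cite{CFL} is the case $\a=\b$, with the midpoints of long induced paths as leaves. More generally, if $\a_i=\b_i=r_i$ for all $i$, then $I_i(t,t')=(\sqrt t-\sqrt{t'})_+^2/(r_i-r_{i+1})$ and
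\[
\Lambda=\max\Big\{\Big(\sum_i\sqrt{c_i(r_i-r_{i+1})}\Big)^2:\ c_i\geq0,\ c_1+\cdots+c_i\leq S_i\text{ for all }i\Big\}.
\]
This is the variational problem of Derrida's generalized random energy model~\cite{Der}. Nested grids in the $N\times N$ torus give in this way the value $(4/\pi-o(1))N^2\ln^2N$ of~\cite{DPRZ}. The use of separated trees goes back to Talagrand~\cite{Tal}, and they appear in~\cite{DLP}, in both cases with the loss of a constant factor.

Trees lose nothing because of the following structure theorem. From now on $n$ is large, and
\[
\e=1/\lceil\ln\ln n\rceil,\qquad h=\Th .
\]
A quantity is called \emph{modest} if it is at most $(\ln\ln n)^{O(1)}$, with an absolute implied constant.

\begin{maintheorem}\label{structure}
There is a modest $\s$ such that $V$ can be partitioned into at most $e^\s$ sets $U$ with the following property. For each $U$ there are two trees $\cT$ and $\cT'$, with the same depth $L\leq\s$ and the same weights, such that
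\begin{enumerate}[(a)]
\item $\cT$ is separated and $\b_i\geq(1+\e)\a_i$ for all $i\leq L$;
\item $\cT'$ has leaf set $U$, and $D(x,y)\leq(1+\e)^5(\rho'(x,y)+h/n)$ for all distinct $x,y\in U$;
\item $S_i'\leq(1+\e)S_i+\s$ for all $i\leq L$.
\end{enumerate}
Here primed quantities refer to $\cT'$.
\end{maintheorem}

The matrices $\rho$ are the hitting-time form of the generalized ultrametric matrices of McDonald, Neumann, Schneider and Tsatsomeros~\cite{MNST} and Nabben and Varga~\cite{NV}. Those authors introduced them as a special class of inverse $M$-matrices. Theorem~\ref{structure} says that, as far as covering is concerned, every chain is built from few members of this class.

Theorem~\ref{main} does not give the constant when $\Tc/\Th$ is smaller than $(\ln\ln n)^C$. We leave that range open.

\begin{conjecture*}
For every fixed $\delta>0$, the cover time of every irreducible Markov chain can be approximated within a factor $1+\delta$ in deterministic polynomial time.
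\end{conjecture*}

\subsection*{Outline of the paper}
Section~\ref{secstruct} proves Theorem~\ref{structure}. We list the states in the order in which one run of the chain discovers them. Two supermartingales show that, along this list, the distances to and from a given state cross a given threshold only a few times. A pigeonhole argument then extracts a large tree on which these distances are determined, relative to the threshold, by the splitting level. We can afford only a modest number of thresholds, and they are chosen by a binary search.

Section~\ref{secest} shows that an inequality between hitting times implies the corresponding inequality between cover times. It also constructs a chain whose hitting times are exactly $\rho$. Covering this chain is a question about a branching process, and $I_i$ is the rate function of one generation. Section~\ref{secupper} proves the upper bound and describes the algorithm. Section~\ref{seclower} proves the lower bound.

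\section{Structural properties}\label{secstruct}
Let $P$ be the transition matrix, $\pi$ the stationary distribution, and $P^*$ the transition matrix of the time reversal. Put $\phi(y)=\frac12\sum_x\pi(x)H(x,y)\in[0,h/2]$. In terms of the fundamental matrix $Z$ (see~\cite[Chapter~2]{AF}) we have $2\phi(y)=Z_{yy}/\pi(y)$, $H(x,y)=2\phi(y)-Z_{xy}/\pi(y)$ and $H^*(y,x)=2\phi(x)-Z_{xy}/\pi(y)$. Hence
\begin{equation}\label{gauge}
H(x,y)=D(x,y)+\phi(y)-\phi(x),\qquad H^*(y,x)=D(x,y)+\phi(x)-\phi(y).
\end{equation}
Since hitting times are non-negative, it follows that
\begin{equation}\label{lip}
|\phi(x)-\phi(y)|\leq D(x,y)\leq2h,\qquad 2(\phi(y)-\phi(x))\leq H(x,y).
\end{equation}
Also $D(x,y)\geq1$ for $x\neq y$.

A \emph{node} of a tree at level $i$ is a maximal set of leaves that share their first $i-1$ coordinates. So the root is at level~$1$, the leaves are at level $L+1$, and a node at level $i\leq L$ has $k_i$ children.

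\subsection{Finding a tree in an ordered set}
\begin{lemma}\label{clean}
Let $A\subseteq V$ be non-empty and linearly ordered. Suppose that each pair $x<z$ in $A$ has a label $\lambda(x,z)$ in a finite set $\Sigma$, and that for each $z$ the sequence $(\lambda(x,z))_{x<z}$ changes value at most $b$ times, where $b\geq1$. Then $A$ contains a tree, with the order inherited from $A$, on which $\lambda(x,z)$ depends only on the level at which $x$ and $z$ split. The tree has depth at most $b+1$ and at least $|A|(|\Sigma|\ln n)^{-O(b)}$ leaves.
\end{lemma}
\begin{proof}
Identify $A$ with $\{0,1,\ldots,|A|-1\}$. For each $z$, let $g_1<g_2<\cdots$ be the values $g\in[2,z]$ with $\lambda(z-g,z)\neq\lambda(z-g+1,z)$. The \emph{type} of $z$ consists of the numbers $e_j=\fl{\log_2g_j}$ and the successive values taken by $g\mapsto\lambda(z-g,z)$. There are $(|\Sigma|\ln n)^{O(b)}$ types. Keep the points of a most frequent type. Among these, keep the points with a most frequent value of the vector $(\fl{z/2^{e_j}}\bmod3)_j$.

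Let $x<z$ be kept. If $\fl{x/2^{e_j}}=\fl{z/2^{e_j}}$ then $z-x<2^{e_j}\leq g_j$. Otherwise $z-x>2^{e_j+1}>g_j$. So $\lambda(x,z)$ is determined by which of the nested partitions into intervals of length $2^{e_j}$ separate $x$ from $z$. Together with the trivial partition and the partition into points, these form a rooted hierarchy of depth at most $b+1$.

It remains to equalize the numbers of children, which we do from the bottom up. Suppose that the nodes at the current level have $d_1\geq d_2\geq\cdots$ surviving children, all of the same shape. Choose $i$ to maximize $id_i$, so that $\sum_jd_j\leq(1+\ln n)\,id_i$. Keep the nodes $1,\ldots,i$, with $d_i$ children each. Each level loses a factor of at most $1+\ln n$ in the number of leaves.
\end{proof}

\subsection{The order of first visits}\label{secorder}
Orders with few crossings are a standard tool in range searching~\cite{CW}. In our setting the chain itself supplies one. Let $\cR$ be a set of $p\geq1$ positive numbers, called \emph{thresholds}. Put
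\[
\eta=\e/20,\qquad\tau=1+\eta,\qquad M=5p(2/\eta)^p,
\]
and let $B$ be the least integer with $\tau^B\geq M$. A sequence of states $(x_t)$ is \emph{good for $z$} if it contains $z$ and if, before the first occurrence of $z$, the following hold for every $r\in\cR$.
\begin{enumerate}[(G1)]
\item Once $H(x_t,z)$ is at most $Mr$, it never afterwards exceeds $\tau Mr$.
\item Each of $H(x_t,z)$ and $H^*(x_t,z)$ passes from $[0,\tau r]$ to $(\tau^2r,\infty)$ at most $B$ times.
\item There is no $t$ with $H^*(x_t,z)\leq\tau r$ and $H(x_t,z)>Mr$.
\end{enumerate}

\begin{lemma}\label{good}
For each $z$, the chain started from $\pi$ is good for $z$ with probability at least $1/M$.
\end{lemma}
\begin{proof}
We use the fact that a non-negative supermartingale started at or below $u$ reaches $\tau u$ with probability at most $1/\tau$.

The process $H(X_{t\wedge T_z},z)$ is such a supermartingale. List the thresholds as $r_1>\cdots>r_p$ and put $r_{p+1}=0$. From the first time the process is at most $Mr_j$, it reaches $[0,Mr_{j+1}]$ without exceeding $\tau Mr_j$ with conditional probability at least $1-1/\tau\geq\eta/2$. If this happens for every $j$ then (G1) holds. So (G1) holds with probability at least $(\eta/2)^p=5p/M$. By the same fact, (G2) fails for $H$ and a given $r$ with probability at most $\tau^{-B}\leq1/M$.

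By time reversal, the expected number of visits to $w$ before $T_z$ is
\begin{equation}\label{visits}
\sum_{t\geq0}\Pr_\pi(X_t=w,\,T_z>t)=\pi(w)H^*(w,z).
\end{equation}
So, for $w_1,\ldots,w_s\neq z$, the reversed path $X_{T_z-1},X_{T_z-2},\ldots,X_0$ begins with $w_1,\ldots,w_s$ with probability
\[
\pi(z)P^*(z,w_1)P^*(w_1,w_2)\cdots P^*(w_{s-1},w_s)H^*(w_s,z).
\]
It is therefore a killed Markov chain on $V\setminus\{z\}$, with transition probabilities
\[
P^*(w,w')H^*(w',z)/H^*(w,z).
\]
Along this chain $1/H^*(\cdot,z)$, taken to be $0$ after killing, is a non-negative supermartingale. Hence (G2) fails for $H^*$ and a given $r$ with probability at most $\tau^{-B}\leq1/M$.

Finally fix $r$, and let $Y$ be the set of states forbidden by (G3). Write $T_Y$ for the hitting time of $Y$, and use a superscript $+$ for hitting times that exclude time $0$. Decomposing at the last visit to $Y$ before $T_z$ and using~\eqref{visits},
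\[
\Pr_\pi(T_Y<T_z)\leq\tau r\sum_{w\in Y}\pi(w)\Pr_w(T_z<T_Y^+)=\tau r\,\pi(z)\Pr_z(T_Y<T_z^+)\leq\frac\tau M .
\]
The equality expresses stationarity of the chain watched on $Y\cup\{z\}$. The last step holds because $1/\pi(z)=\E_zT_z^+\geq Mr\,\Pr_z(T_Y<T_z^+)$.

Altogether the chain is good for $z$ with probability at least $(5p-2p-\tau p)/M\geq1/M$.
\end{proof}

\subsection{Regular trees}
Consider a tree with all $k_i\geq2$. An ordered pair of leaves $(x,y)$ has \emph{direction} forward if $x<y$ and backward if $x>y$. For each level $i$ and each direction, take the minimum of $D(x,y)$ over the pairs with that direction that split at level $i$. Call the two minima $a_i^-\leq b_i^-$. Define $a_i^+\leq b_i^+$ in the same way from the two maxima. The tree is \emph{regular at $r$} if, for both $c=a$ and $c=b$,
\[
c_i^-\leq r\ \text{ and }\ i\leq j\quad\Longrightarrow\quad c_j^+\leq(1+\e)r .
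\]

\begin{lemma}\label{regular}
Let $\cR_0$ be a non-empty set of positive numbers with $|\cR_0|$ modest. There is a modest $\s_0$ such that every non-empty $A\subseteq V$ contains a tree that is regular at every $r\in\cR_0$, has depth at most $\s_0$, and has at least $e^{-\s_0}|A|$ leaves.
\end{lemma}
\begin{proof}
We use the notation of Section~\ref{secorder} with $\cR=\cR_0\cup\tau^6\cR_0$. Then $p$, $\ln M$ and $B$ are modest. We shrink $A$ in five steps, each of which loses a factor whose logarithm is modest.

\medskip\noindent\textbf{Step 1: slabs.}
For $r\in\cR$, say that two states lie in the same \emph{$r$-slab} if they have the same value of $\fl{\phi/(\eta r)}$. For each $r$ in turn, keep the points for which this value has a most frequent residue modulo $\lceil4M/\eta\rceil$. Two remaining points in different $r$-slabs have $|\phi(x)-\phi(y)|>3Mr$, and so $D(x,y)>3Mr$ by~\eqref{lip}. Within one $r$-slab, \eqref{gauge} gives
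\begin{equation}\label{slab}
|H(x,y)-D(x,y)|\leq\eta r,\qquad|H^*(y,x)-D(x,y)|\leq\eta r .
\end{equation}

\medskip\noindent\textbf{Step 2: the order.}
By Lemma~\ref{good}, some sequence is good for at least a fraction $1/M$ of the remaining points. Keep these points and order them by first occurrence.

\medskip\noindent\textbf{Step 3: making slabs into intervals.}
Call a pair $x<z$ \emph{$r$-near} if $H(w,z)\leq Mr$ for some kept point $w\leq x$. By (G1), an $r$-near pair has $H(x,z)\leq\tau Mr$. If $(x,z)$ is $r$-near and $x<y<z$, then $(y,z)$ is $r$-near. So we can apply Lemma~\ref{clean} with $b=p$, labelling each pair by the set of $r$ for which it is $r$-near. We pass to the resulting tree, on which nearness depends only on the splitting level.

If the pairs that split at level $i$ are $r$-near, then so are those that split at any level $j>i$. To see this, take leaves $x<y<z$ such that $x,z$ split at level $i$ and $y,z$ split at level $j$. It follows that for any leaves $x<y<z$ with $H(x,z)\leq Mr$, both $H(x,y)$ and $H(y,z)$ are at most $\tau Mr$. By~\eqref{lip} we then have $\phi(z)-Mr\leq\phi(y)\leq\phi(x)+Mr$. In view of Step~1,
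\begin{equation}\label{interval}
\text{if $x<y<z$, $H(x,z)\leq Mr$ and $x,z$ lie in one $r$-slab, then $y$ lies in that slab.}
\end{equation}

\medskip\noindent\textbf{Step 4: fixing the distances.}
Fix a leaf $z$ and $r\in\cR$. Suppose that some leaf $x<z$ has $\min\{D(x,z),D(z,x)\}\leq r$, and let $x_0$ be the first one. Then $x_0$ and $z$ lie in the same $r$-slab. By~\eqref{slab}, one of $H(x_0,z)$ and $H^*(x_0,z)$ is at most $\tau r$. In either case $H(x_0,z)\leq Mr$, using (G3) in the second. So by~\eqref{interval} all leaves from $x_0$ to $z$ lie in one $r$-slab. Now \eqref{slab} and (G2) show that each of the sequences $(D(x,z))_{x<z}$ and $(D(z,x))_{x<z}$ passes from $[0,r]$ to $(\tau^3r,\infty)$ at most $B$ times. This is also true if there is no such $x_0$.

Attach a bit to each term of each of these sequences. The bit is $1$ if the term is at most $r$, and $0$ if the term exceeds $\tau^3r$. Otherwise it equals the previous bit, or $0$ if there is none. Label the pair $x<z$ by its $2p$ bits and apply Lemma~\ref{clean} with $b=2p(2B+1)$. We obtain a tree of modest depth with the following property, for each $r\in\cR$.
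\begin{equation}\label{levelwise}
\begin{gathered}
\text{If one pair with a given level and direction has $D\leq r$,}\\
\text{then all pairs with that level and direction have $D\leq\tau^3r$.}
\end{gathered}
\end{equation}

\medskip\noindent\textbf{Step 5: comparing levels.}
Delete each level with $k_i<2/\eta$, by fixing that coordinate. This preserves~\eqref{levelwise}. We claim that the tree is now regular at every $r\in\cR_0$. The case $i=j$ follows from~\eqref{levelwise}, so let $i<j$. Note that $\tau^9\leq1+\e$.

Suppose that $a_i^-\leq r$. By~\eqref{levelwise} we can find a leaf $x$ and a set $Y$ of $k_j$ leaves, pairwise splitting at level $j$, with $D(x,y)\leq\tau^3r$ for all $y\in Y$. These points all lie in one $r$-slab, so $H(x,y)\leq\tau^4r$. For the chain started at $x$, some $y\in Y$ is the first point of $Y$ to be hit with probability at most $1/k_j$. Then
\[
\tau^4r\geq H(x,y)\geq(1-1/k_j)\min_{y'\in Y\setminus\{y\}}H(y',y).
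\]
So some $y'$ has $H(y',y)\leq\tau^5r$, and hence $D(y',y)\leq\tau^6r$. Applying~\eqref{levelwise} at the threshold $\tau^6r$ gives $a_j^+\leq\tau^9r$.

Suppose that $b_i^-\leq r$. Fix a node at level $i$. By~\eqref{levelwise} its leaves all lie in one $r$-slab, and $H(x,y)\leq\tau^4r$ whenever $x$ and $y$ lie in different children. Fix a direction. In the $l$th child choose a pair $(y_l,y_l')$ with this direction that splits at level $j$. Let $Y=\{y_l:l\leq k_i\}$, and let $u_l\leq\tau^4r$ be the mean time to reach $Y\setminus\{y_l\}$ from $y_l$. A trip from $y_l$ to $Y\setminus\{y_l\}$ and back takes mean time at most $2\tau^4r$. By the renewal--reward theorem, $y_l$ is the most recently visited point of $Y$ for a long-run fraction of time that is at least $u_l/(2\tau^4r)$. These fractions sum to one, so some $l$ has $u_l\leq2\tau^4r/k_i\leq\eta\tau^4r$. For this $l$,
\[
H(y_l,y_l')\leq u_l+\tau^4r\leq\tau^5r ,
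\]
and so $D(y_l,y_l')\leq\tau^6r$. The direction was arbitrary, so \eqref{levelwise} gives $b_j^+\leq\tau^9r$.
\end{proof}

\subsection{Choosing the thresholds: proof of Theorem~\ref{structure}}\label{secsearch}
Put $D_a(x,y)=\min\{D(x,y),D(y,x)\}$ and $D_b(x,y)=\max\{D(x,y),D(y,x)\}$. Consider a tree that is regular at $r$, and let $c\in\{a,b\}$. Let $i$ be the first level with $c_i^-\leq r$, or $L+1$ if there is none, and define $S^c(r)=S_{i-1}$. The nodes at level $i$ divide the leaves into $e^{S^c(r)}$ blocks of equal size. We have $D_c>r$ between different blocks and $D_c\leq(1+\e)r$ inside a block.

Suppose that a second tree is formed from at least a fraction $e^{-\s_1}$ of these leaves. Write $\widetilde S^c$ for its version of $S^c$. Whenever it is regular at the threshold concerned,
\begin{equation}\label{hered}
\widetilde S^c((1+\e)r)\leq S^c(r),\qquad\widetilde S^c(r/(1+\e))\geq S^c(r)-\s_1 .
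\end{equation}
For the first inequality, points in different new blocks lie in different old blocks. For the second, each new block lies inside an old block.

Let $r_q=2h(1+\e)^{-q}$ for $q\in\mathbb Z$, and let $Q$ be least with $r_Q\leq h/n$. A \emph{target} is a number $s\leq\ln n$ of the form $(1+\e)^g\ln2$, with $g\geq0$ an integer. The number of targets is modest, and so is $\ln Q$.

Start from a non-empty set $A\subseteq V$. For each $c\in\{a,b\}$ and each target $s$ we maintain integers $q<q'$, initially $q=0$ and $q'=Q+1$. In each round, every pair $(c,s)$ with $q'>q+1$ proposes the threshold $r_m$, where $m=\fl{(q+q')/2}$. By Lemma~\ref{regular}, we replace the current set by a tree inside it that is regular at all proposed thresholds. Each proposing pair then sets $q=m$ if $S^c(r_m)<s$, and $q'=m$ otherwise. After $O(\ln Q)$ rounds every pair has $q'=q+1$. In one last round we pass to a tree that is regular at $r_{q-1}$ and $r_{q+2}$ for every pair.

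The final tree has modest depth $L$ and at least $e^{-\s_1}|A|$ leaves, for a modest $\s_1\geq1$. By~\eqref{hered}, and because $D\leq r_0$, it satisfies for each pair $(c,s)$
\begin{equation}\label{search}
S^c(r_{q-1})<s,\qquad\text{and}\qquad q=Q\ \text{ or }\ S^c(r_{q+2})\geq s-\s_1 .
\end{equation}
We claim that for all levels $i$ and $j$ of the final tree,
\begin{equation}\label{shift}
S_j\geq(1+\e)(S_{i-1}+\s_1)\quad\Longrightarrow\quad c_j^+\leq(1+\e)^4\Big(\min_{l\leq i}c_l^-+\frac hn\Big).
\end{equation}
Indeed, there is then a target $s$ with $S_{i-1}+\s_1<s\leq S_j$. By the first part of~\eqref{search}, some level $l\leq j$ has $c_l^-\leq r_{q-1}$. Regularity gives $c_j^+\leq(1+\e)^2r_q$, which is enough if $q=Q$. Otherwise $S^c(r_{q+2})>S_{i-1}$, so that $c_l^->r_{q+2}$ for all $l\leq i$. This proves~\eqref{shift}.

Define weights by
\[
\a_i=(1+\e)^{-1}\min_{l\leq i}a_l^-,\qquad\b_i=\min_{l\leq i}b_l^- .
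\]
Reversing the order of the $i$th coordinate exchanges the two directions at level $i$ and affects no other level. Orient each level so that $a_i^-$ belongs to the forward direction. This gives a weighted tree $\cT$ that satisfies~(a).

Now orient each level instead so that $a_i^+$ belongs to the forward direction. For $0\leq i\leq L$, let $j(i)$ be the largest $j\in\{0,\ldots,L\}$ with $S_j<(1+\e)(S_i+\s_1)$. In particular $j(L)=L$. Fixing the first $j(0)$ coordinates divides the leaves into at most $e^{2\s_1}$ sets $U$. On each of them form a tree $\cT'$ whose $i$th coordinate is the block of coordinates $j(i-1)+1,\ldots,j(i)$, ordered lexicographically. An empty block gives $k_i'=1$. Then (b) follows from~\eqref{shift}, and $S_i'\leq S_{j(i)}\leq(1+\e)S_i+2\s_1$ gives~(c).

Finally, start with $A=V$, remove the leaves of the final tree, and repeat. After at most $1+e^{\s_1}\ln n$ repetitions nothing is left. \qed

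\section{Estimating cover times from hitting times}\label{secest}
\subsection{Comparison and concentration}
For non-empty $A\subseteq V$ let $C_A=\max_{y\in A}T_y$ and $F(x,A)=\E_xC_A$. For a measure $\mu$ write $H(x,\mu)=\sum_y\mu(y)H(x,y)$. The first two lemmas refine Matthews' argument by replacing the uniform measure on the unvisited states with a measure $\mu_A$. For graphs, $\mu_V$ is identified in~\cite{Agh1} as the law of the last vertex found by a stationary walk. The telescoping in Lemma~\ref{compare} is used with uniform measures in~\cite{Agh2}.

\begin{lemma}\label{weights}
For each non-empty $A$ there are a constant $c_A$ and a probability measure $\mu_A$ on $A$ such that $F(x,A)=c_A+H(x,\mu_A)$ for all $x\in V$. If $y\in A'\subseteq A$ then $\mu_{A'}(y)\geq\mu_A(y)$.
\end{lemma}
\begin{proof}
Let $g=1+(P-I)F(\cdot,A)$ and $\mu_A(x)=\pi(x)g(x)$. Then $\mu_A$ has total mass one. Conditioning on the first step shows that $g(x)=0$ for $x\notin A$, and that $g(x)=\E_x(T_x^+-C_A)_+$ for $x\in A$. The latter is non-negative and can only grow when $A$ shrinks. The case $A=\{y\}$ gives $1+(P-I)H(\cdot,y)=\mathbf 1_y/\pi(y)$. So $F(\cdot,A)-H(\cdot,\mu_A)$ is harmonic, and therefore constant.
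\end{proof}

We have $c_{\{y\}}=0$. If $a\in A$ and $A'=A\setminus\{a\}$ is non-empty, then $F(a,A)=F(a,A')$, and so
\begin{equation}\label{drop}
c_A-c_{A'}=\sum_{y\in A'}\big(\mu_{A'}(y)-\mu_A(y)\big)H(a,y)\geq0 .
\end{equation}

\begin{lemma}\label{compare}
Consider a second finite irreducible chain whose state space contains $A$, in which each step takes a non-negative amount of time determined by the current state. Let $\rho(x,y)$ be its mean hitting times and $F'(x,A)$ its mean time to cover $A$. Let $x\in A$ and $\lambda,\delta\geq0$.
\begin{enumerate}[(a)]
\item If $D\leq\lambda\rho+\delta$ on pairs of distinct points of $A$, then $F(x,A)\leq\lambda F'(x,A)+n\delta+h$.
\item If $D\geq\lambda\rho$ on pairs of distinct points of $A$, then $F(x,A)\geq\lambda F'(x,A)-h$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $m=|A|\geq2$. Let $x=a_1,a_2,\ldots,a_m$ be the order in which the second chain discovers $A$, and let $A_j=\{a_j,\ldots,a_m\}$. Define non-negative measures $w_j$ on $A_{j+1}$ by $w_1=\mu_{A_2}$ and $w_j=\mu_{A_{j+1}}-\mu_{A_j}$ for $2\leq j<m$. Each has mass at most one. For a matrix $K$ put
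\[
\Gamma(K)=\sum_{j<m}\ \sum_{y\in A_{j+1}}w_j(y)K(a_j,y).
\]
By~\eqref{drop}, $\Gamma(H)=H(x,\mu_{A_2})+c_{A_2}=F(x,A)$, whatever the order. If $K(a,y)=f(y)-f(a)$ for a function $f$, then the sum telescopes to $f(a_m)-f(x)$. Taking $f=\phi$ and using~\eqref{gauge} gives $|\Gamma(D)-F(x,A)|\leq h$.

Next take $f(y)$ to be the time at which the second chain discovers $y$. The measure $w_j$ is known when $a_j$ is discovered. At that moment the conditional mean of $f(y)-f(a_j)$ is $\rho(a_j,y)$, for each $y\in A_{j+1}$. Hence $\E\Gamma(\rho)=\E f(a_m)=F'(x,A)$. Both claims follow because $\Gamma$ is linear with non-negative coefficients, whose sum is at most $n$.
\end{proof}

\begin{lemma}\label{conc}
With $\lambda=\e/h$ we have $\E_x\exp\{\lambda C_A/(1+\e)\}\leq\exp\{\lambda F(x,A)\}$.
\end{lemma}
\begin{proof}
For $t\leq C_A$ let $A_t$ be the set of points of $A$ not visited before time $t$, and put
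\[
Y_t=\exp\Big\{\frac{\lambda t}{1+\e}+\lambda c_{A_t}\Big\}\big(1+\lambda H(X_t,\mu_{A_t})\big).
\]
Let $t<C_A$. Replacing $A_t$ by $A_{t+1}=A_t\setminus\{X_t\}$ lowers $c_{A_t}$ by some $\Delta\geq0$ and raises $H(X_t,\mu_{A_t})$ by the same $\Delta$, by~\eqref{drop}. This does not increase $Y_t$. The next step of the chain then lowers the last factor by $\lambda$ in expectation. That factor is at most $1+\e$, so it is multiplied in expectation by at most $e^{-\lambda/(1+\e)}$. Thus $Y_{t\wedge C_A}$ is a non-negative supermartingale. It starts at or below $e^{\lambda F(x,A)}$ and ends at $e^{\lambda C_A/(1+\e)}$.
\end{proof}

By Jensen's inequality, if $V$ is the union of $K$ sets $U$ then
\begin{equation}\label{union}
F(x,V)\leq(1+\e)\Big(\max_UF(x,U)+\frac{h\ln K}\e\Big).
\end{equation}

\subsection{The chain of a weighted tree}\label{secmodel}
Take a weighted tree with $L\geq1$ and $\g_i=\b_i-\a_i>0$ for all $i\leq L$. Put
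\[
p_i=\frac{\g_i}{\b_i-\a_{i+1}}\quad(i\leq L),\qquad\theta_i=\frac{\g_{i+1}}{\b_i-\a_{i+1}}\quad(i<L).
\]
These numbers lie in $(0,1]$. A \emph{pass} of a node at level $i$ goes through its children in order and enters each one independently with probability $p_i$. Entering a leaf is a visit to that leaf. Entering any other child means making passes of that child, stopping after each one with probability $\theta_i$. The \emph{tree chain} makes passes of the root forever. It waits for time $\g_1$ before each pass of the root, and all other steps take no time.

For $i<L$, the number of passes of a given child during one pass of a node at level $i$ has generating function
\[
f_i(z)=1-p_i+p_i\,\frac{\theta_iz}{1-(1-\theta_i)z}.
\]
Put $z_i(s)=(\a_i+s)/(\b_i+s)=e^{-\g_i\psi_i(s)}$. Direct substitution gives
\begin{equation}\label{mobius}
\frac{\theta_iz_{i+1}(s)}{1-(1-\theta_i)z_{i+1}(s)}=\frac{\a_{i+1}+s}{\b_i+s},\qquad f_i(z_{i+1}(s))=z_i(s).
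\end{equation}
Since $1-p_L=z_L(0)$, a pass of a node at level $i$ misses a given leaf of that node with probability $z_i(0)=\a_i/\b_i$.

\begin{lemma}\label{model}
The mean hitting times between leaves in the tree chain are given by $\rho$. If $\mathsf N$ is the number of complete passes of the root needed to visit every leaf, then the mean time to cover the leaves, from any leaf, lies between $\g_1\E\mathsf N-\b_1$ and $\g_1\E\mathsf N$.
\end{lemma}
\begin{proof}
Start at $x$, and let $y$ split from $x$ at level $i$. The rest of the current pass at level $i$ misses $y$ with probability $\a_i/\b_i$ if $x<y$, and with probability one if $x>y$. For each $j<i$, the further passes of the common ancestor at level $j+1$, made before that ancestor is left, all miss $y$ with probability
\[
\frac{\theta_j}{1-(1-\theta_j)z_{j+1}(0)}=\frac{\b_{j+1}}{\b_j}.
\]
So the rest of the current pass of the root misses $y$ with probability $\rho(x,y)/\b_1$. From the end of a pass of the root, the mean time to hit any given leaf is $\g_1/(1-\a_1/\b_1)=\b_1$. This proves the first claim.

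For the upper bound in the second claim, ignore the rest of the current pass. For the lower bound, start at the end of a pass and ignore all visits made before $x$ is hit.
\end{proof}

For $i<L$, let $q_i(N,N')$ be the probability that $N$ passes of a node at level $i$ produce at most $N'$ passes of a given child. Let $q_L(N,0)=(\a_L/\b_L)^N$, the probability that $N$ passes at level $L$ miss a given leaf. We set $\g_{L+1}=0$.

\begin{lemma}\label{ldp}
Let $N,N'\geq0$ be integers, with $N'=0$ if $i=L$, and let $I=I_i(N\g_i,N'\g_{i+1})$. Then
\[
\frac{e^{-I}}{N+N'+1}\leq q_i(N,N')\leq e^{-I}\qquad\text{and}\qquad q_i\big((N-1)_+,(N'-1)_+\big)\geq\frac{q_i(N,N')}{N+1}.
\]
\end{lemma}
\begin{proof}
For $i=L$ we have $q_L(N,0)=e^{-I}$ and the claims are clear. Let $i<L$. The child is entered $\mathrm{Bin}(N,p_i)$ times. These entries use at most $N'$ passes exactly when the first $N'$ stopping trials contain at least that many successes. Hence $q_i(N,N')=\Pr(Y\leq N')$, where $Y$ is the sum of independent $\mathrm{Bin}(N,p_i)$ and $\mathrm{Bin}(N',1-\theta_i)$ variables. By~\eqref{mobius} and the substitution $v=\theta_iz/(1-(1-\theta_i)z)$,
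\[
e^{-I}=\inf_{0<z<1}f_i(z)^Nz^{-N'}=\inf_{0<v<1}\E v^{Y-N'} .
\]
So the upper bound is Markov's inequality.

For the lower bound there are three cases. If $Y\geq N'$ almost surely, then letting $v\to0$ gives $e^{-I}=q_i(N,N')$. If $\E Y\leq N'$, then Markov's inequality gives $q_i(N,N')\geq1/(N'+1)$. Otherwise we can choose $v\in(0,1)$ so that the law of $Y$ tilted by $v^Y$ has mean $N'$. The tilted law is again that of a sum of independent Bernoulli variables. When such a sum has an integer mean, the mean is a mode (Darroch~\cite{Dar}). So the tilted law gives $N'$ probability at least $1/(N+N'+1)$, and $\Pr(Y=N')\geq\E v^{Y-N'}/(N+N'+1)$.

The last inequality is clear if $N=0$ or $N'=0$. Otherwise, if $N$ non-negative integers have sum at most $N'$, then deleting a largest one leaves a sum of at most $N'-1$. A union bound over the deleted index completes the proof.
\end{proof}

\subsection{Properties of the rate functions}
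The following facts hold for all weights, including those with $\a_i=\b_i$. The function $I_i$ is non-decreasing in $t$, non-increasing in $t'$, and homogeneous of degree one. Letting $s\to\infty$ shows that $I_i\geq0$. Since $\psi_i\leq\psi_{i+1}$, we have $I_i(t,t)=0$. For $i\leq j\leq L+1$ and $s>-\a_j$, telescoping gives
\begin{equation}\label{tele}
t_i\psi_i(s)-t_j\psi_j(s)\leq\sum_{i\leq l<j}I_l(t_l,t_{l+1}).
\end{equation}
Take $i=1$ and $s=\b_1/\e$, and use $\psi_1(s)\geq1/(s+\b_1)$ and $\psi_j(s)\leq1/s$. This gives
\begin{equation}\label{start}
t_j\geq\frac{t_1}{1+\e}-\frac{\b_1}\e\sum_{l<j}I_l(t_l,t_{l+1}).
\end{equation}
In a separated tree $\b_1\leq2h$, by~\eqref{lip}. So~\eqref{tele}, with $i=1$, $j=L+1$ and $s\downarrow0$, gives $\cM\leq2h\ln n$. Together with~\eqref{matthews}, this shows that Theorem~\ref{main} is trivial for bounded $n$.

From now on we write $u\preceq v$ if $u\leq(1+O(\e))v+\s h$ for some modest $\s$. We shall define a number $W$, computable in polynomial time, and prove
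\begin{equation}\label{cycle}
\Tc\preceq W\preceq\cM\preceq\Tc .
\end{equation}
This implies both parts of Theorem~\ref{main}.

\section{Upper bound}\label{secupper}
\subsection{The first two inequalities of~\eqref{cycle}}
Fix a class $U$ of Theorem~\ref{structure}, with its trees $\cT$ and $\cT'$. If $L=0$ then $U$ is a single point, $F(x,U)\leq h$, and we put $W_U=0$. Otherwise consider the tree chain of $\cT'$. Let $\bar N$ be the least integer with $(1+\e)^{\bar N}\geq n^3$, and put
\[
\xi=\frac{\e}{L(\bar N+1)^L}.
\]
Then $\ln(1/\xi)$ is modest. Call a sequence of integers $N_1,\ldots,N_{L+1}\in[0,\bar N]$ with $N_{L+1}=0$ \emph{viable} if
\begin{equation}\label{viable}
\prod_{j\leq i}k_j'\,q_j(N_j,N_{j+1})\geq\xi\qquad\text{for all }i\leq L.
\end{equation}
The zero sequence is viable. Let $N^*$ be the largest first term of a viable sequence, and define
\[
W_U=\g_1N^*,\qquad W=\max_UW_U .
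\]

\begin{lemma}\label{up1}
$F(x,U)\preceq W_U$ for all $x\in V$.
\end{lemma}
\begin{proof}
Make $N^*+1$ passes of the root. For a leaf $y$, let $N_i(y)$ be the number of passes made of its ancestor at level $i$. Given $N_i(y)$, the leaf is missed with probability $(\a_i/\b_i)^{N_i(y)}\leq(1+\e)^{-N_i(y)}$. So the probability that some missed leaf has some $N_i(y)>\bar N$ is at most $Ln^{-2}\leq\e$.

Any other missed leaf gives a sequence $N_1(y),\ldots,N_L(y),0$ with entries in $[0,\bar N]$ and first term $N^*+1$. This sequence is not viable, so it has an initial segment $N_1,\ldots,N_{i+1}$ that violates~\eqref{viable}. The expected number of nodes at level $i+1$ that realize a given segment is at most the product in~\eqref{viable}, which is less than $\xi$. There are at most $L(\bar N+1)^L$ segments.

Hence $N^*+1$ passes visit every leaf with probability at least $1-2\e$. By independent repetition, $\E\mathsf N\leq(N^*+1)/(1-2\e)$. For $x\in U$ the lemma now follows from Lemma~\ref{model}, Lemma~\ref{compare}(a) and Theorem~\ref{structure}(b). Any other starting state adds at most $h$.
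\end{proof}

\begin{lemma}\label{up2}
$W_U\preceq\Lambda(\cT)$.
\end{lemma}
\begin{proof}
Take a viable sequence with $N_1=N^*$ and put $t_i=\g_iN_i$. By Lemma~\ref{ldp} and Theorem~\ref{structure}(c),
\[
\sum_{l\leq i}I_l(t_l,t_{l+1})\leq S_i'+\ln(1/\xi)\leq(1+\e)S_i+\s_2\qquad\text{for all }i\leq L,
\]
where $\s_2$ is modest. Let $j$ be the first level with $S_j\geq\s_2/\e$, or $L+1$ if there is none. The terms with $l<j$ have a modest sum, so \eqref{start} gives $t_1\preceq t_j$. Replace $t_1,\ldots,t_{j-1}$ by $t_j$, which makes those terms zero. Then divide the whole sequence by $1+2\e$. The result is admissible for $\cT$, so $t_j\leq(1+2\e)\Lambda(\cT)$.
\end{proof}

Lemma~\ref{up1} and~\eqref{union} give $\Tc\preceq W$. Every tree $\cT$ is separated, so Lemma~\ref{up2} gives $W\preceq\cM$.

\subsection{Computing $W$}
The matrices $H$, $H^*$ and $D$ and the function $\phi$ are found by solving rational linear systems. Apart from Step~2 of Lemma~\ref{regular}, the construction in Section~\ref{secstruct} consists of comparisons and of choosing most frequent values. A comparison of some $S_i$ with a target amounts to comparing two integers with $n^{o(1)}$ digits.

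For Step~2 we use the method of conditional expectations. For each $z$, a finite automaton reading a sequence decides whether it is good for $z$. It records which levels in (G1) have been reached and how far each count in (G2) has advanced. It rejects at the first violation, and it accepts if it reads $z$ before rejecting. It has $n^{o(1)}$ states and changes state only a modest number of times. Given the current states of the chain and of the automaton, the probability of eventual acceptance is found from a linear system of polynomial size. Let $\Phi$ be the sum of these probabilities over the points $z$ of the current set $A$.

By Lemma~\ref{good}, some first term gives $\Phi\geq|A|/M$. While some automaton is undecided, let $Y$ be the non-empty set of states whose reading would change the state of some automaton. Nothing changes until the chain next enters $Y$. So the current value of $\Phi$ is an average of the values obtained by appending a point of $Y$. We append a point that maximizes $\Phi$. After polynomially many steps all automata have decided, and at least $|A|/M$ have accepted. The sequence need not be a possible path of the chain, but Lemma~\ref{regular} uses only (G1)--(G3).

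Finally, the numbers $q_i(N,N')$ with $N,N'\leq\bar N$ are explicit rationals of polynomial length. For each $N_1$ we test viability by dynamic programming. For each $i$ and each value of $N_{i+1}$, we store the largest product in~\eqref{viable} among segments that have satisfied~\eqref{viable} so far. This finds $N^*$, and hence $W$, in polynomial time.

\section{Lower bound}\label{seclower}
Let $(t_i)$ be admissible for a separated tree of any depth $L\geq1$. We show that $t_1\preceq\Tc$, which gives the last inequality of~\eqref{cycle}. Let $\s\geq1$ be a modest number, to be fixed in Section~\ref{secround}.

\subsection{Reducing the depth}
If $S_L<\s/\e$, then~\eqref{start} with $j=L+1$ shows that $t_1/h$ is modest, and we are done. Otherwise let $i_1$ be the first level with $S_{i_1}\geq\s/\e$. By~\eqref{start}, $t_1\preceq t_{i_1}$. Let $i_{g+1}$ be the first level with $S_{i_{g+1}}>(1+\e)S_{i_g}$, for as long as there is one. This gives levels $i_1<\cdots<i_G$ with $G=O((\ln\ln n)^2)$, whatever the value of $\s$. Put $i_0=0$ and $i_{G+1}=L+1$.

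For $g\leq G$, merge the coordinates $i_{g-1}+1,\ldots,i_g$ into one, ordered lexicographically, and give it the weights $\a_{i_g},\b_{i_g}$. Fix the coordinates after $i_G$. The new tree is separated. Take $t_{i_g}/(1+\e)^2$ as the $g$th term of a new sequence. By~\eqref{tele}, the first $g$ terms of the sum in~\eqref{adm} for the new tree add up to at most
\[
\frac{S_{i_{g+1}-1}}{(1+\e)^2}\leq\frac{S_{i_g}}{1+\e}\leq S_{i_g}-\frac\s2 .
\]
We may therefore assume that the tree has depth $L=G$, and that
\begin{equation}\label{slack}
\sum_{j\leq i}I_j(t_j,t_{j+1})\leq S_i-\s/2\qquad\text{for all }i\leq L.
\end{equation}

\subsection{Separating the weights}
The tree chain requires $\a_i<\b_i$. Put $\zeta=\e/L$ and $e_i=\zeta\sum_{j\geq i}\a_j\leq\e\a_i$, and define new weights
\[
\tilde\a_i=\a_i+e_{i+1},\qquad\tilde\b_i=\b_i+e_i .
\]
For $s>-\tilde\a_{i+1}$ we have $s+e_{i+1}>-\a_{i+1}$, and
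\[
\tilde\psi_i(s)\leq\psi_i(s+e_{i+1}),\qquad\tilde\psi_{i+1}(s)\geq\psi_{i+1}(s+e_{i+1}).
\]
Hence $\tilde I_i\leq I_i$, and \eqref{slack} remains true. We now drop the tildes. The new weights satisfy
\[
D\geq\rho/(1+\e)\ \text{ on distinct leaves},\qquad\g_i\geq\zeta\b_i/2,\qquad\b_1\leq4h .
\]

\subsection{Rounding}\label{secround}
Let $n_i=t_i/\g_i$ for $i\leq L$. Applying~\eqref{tele} with $j=L+1$ and $s\downarrow0$ gives $n_i\ln(\b_i/\a_i)\leq\ln n$. So $n_i\leq2\zeta^{-1}\ln n\leq\ln^2n$. Define
\[
N_i=\big(\fl{n_i}-(L-i)\big)_+\quad(i\leq L),\qquad N_{L+1}=0,\qquad q_i=q_i(N_i,N_{i+1}).
\]
For $i<L$, apply the lower bound of Lemma~\ref{ldp} to the pair $(\fl{n_i},\fl{n_{i+1}}+1)$, using the monotonicity of $I_i$. Then apply the last inequality of that lemma $L-i$ times, which turns this pair into $(N_i,N_{i+1})$. We obtain
\[
q_i\geq e^{-I_i(t_i,t_{i+1})}(\ln n)^{-O(L)} .
\]
For $i=L$ this bound is immediate. By~\eqref{slack},
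\[
m_i:=\prod_{j\leq i}k_jq_j\geq\exp\{\s/2-O(L^2\ln\ln n)\}.
\]
We can therefore fix a modest $\s$ for which $m_i\geq L/\e$ for all $i\leq L$.

\subsection{Finding an unvisited leaf}
Let $u_i$ be the probability that $N_i$ passes of a node at level $i$ leave one of its leaves unvisited, and put $u_{L+1}=1$. The children of the node behave independently, and making fewer passes of a child can only help. Hence
\[
u_i\geq1-(1-q_iu_{i+1})^{k_i}\geq\frac{k_iq_iu_{i+1}}{1+k_iq_iu_{i+1}} .
\]
Taking reciprocals and iterating gives
\[
\frac1{u_1}\leq1+\sum_{i\leq L}\frac1{m_i}\leq1+\e .
\]
So $\E\mathsf N\geq N_1/(1+\e)$, while $\g_1N_1\geq t_1-4Lh$. Lemma~\ref{model} and Lemma~\ref{compare}(b) now give $t_1\preceq\Tc$. This completes the proof of~\eqref{cycle}, and of Theorem~\ref{main}.

\medskip
The first claim of Corollary~\ref{cor} follows at once. For the second, Lemma~\ref{conc} and the inequality $u_+\leq e^u$ give
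\[
\E_x\big(C_V-(1+\e)F(x,V)\big)_+\leq(1+\e)h/\e .
\]
Hence
\[
\E_x|C_V-F(x,V)|=2\E_x\big(C_V-F(x,V)\big)_+\leq2\e\Tc+4h/\e=o(\Tc).
\]
By Lemma~\ref{weights} we have $|F(x,V)-\Tc|\leq h$ for every $x$, and the corollary follows.

\end{document}
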